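\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Amalgamation in varieties of groups]{Amalgamation in varieties of groups and in semi-abelian categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a variety of groups has the amalgamation property if and only if it is abelian or is the variety of all groups. This answers Problem~6 of Hanna Neumann's \emph{Varieties of groups} (1967). The same holds for Lie algebras over an arbitrary field. Both results come from a construction available in any semi-abelian category with amalgamation: an abelian subobject $U$ of an object $G$ with $U\le[U,G]$ gives arbitrarily long chains of copies of $G\times G$, in which non-adjacent terms commute but conjugation still carries $U$ from one end to the other. For groups and Lie algebras, a non-trivial law bounds the length of such a chain. The construction also shows that in a locally finite semi-abelian variety with amalgamation, finite solvable algebras are nilpotent.
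\end{abstract}

\maketitle

Hartl and Loiseau \cite{HL} describe internal actions by means of the cross-effect $(A|G)$, and show that an action of $G$ on $A$ becomes conjugation inside $A\rtimes G$. To realize two actions on $A$ by conjugation inside one object, one is led to amalgamate two semi-direct products over $A$. Indeed, Borceux, Janelidze and Kelly \cite{BJK} showed that representability of actions is governed by amalgamation of kernels of split epimorphisms. So it is natural to ask which semi-abelian categories have the \emph{amalgamation property}: any two objects with a common subobject embed compatibly in a third.

For varieties of groups this is an old question. Abelian varieties have the property, and so does the variety of all groups, by Schreier's theorem \cite{S}. Problem~6 of Hanna Neumann's book \cite{N} asks whether there is any other; see also \cite{KN,KMPT}. It has long been known that another such variety could contain no finite non-abelian group, because amalgamation over abelian normal subgroups would produce arbitrarily large linear groups. But Ol'shanskii \cite{O} constructed non-abelian varieties all of whose finite groups are abelian, and the classical argument says nothing about these. We know of no earlier treatment of this remaining case.

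Our main result, Theorem \ref{main}, settles the problem: \emph{a non-abelian variety of groups with the amalgamation property contains all groups.} More generally, if a class of groups closed under subgroups and finite products has the amalgamation property and satisfies a non-trivial law, then its members are residually central (Theorem \ref{rescentral}). We also obtain the classification for Lie algebras (Theorem \ref{lie}). There the point is that the field is arbitrary; over an infinite field every non-abelian variety contains the Heisenberg algebra, and the classical argument can be adapted.

Similar lists are known for other conditions on actions. Among non-abelian varieties of non-associative algebras over an infinite field of characteristic not~$2$, Lie algebras are singled out by local algebraic cartesian closedness \cite{GV} and by representability of actions \cite{GTVV}. A recent preprint \cite{L} shows that the locally algebraically cartesian closed varieties of groups are the abelian ones and the variety of all groups. We do not use these results.

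The main construction needs only products and the commutator of subobjects from \cite{HL,MM}, so sections 1 and 2 carry it out in a semi-abelian category. This gives a restriction on all locally finite semi-abelian varieties with amalgamation (Corollary \ref{locfin}); for restrictions on the commutator under the hypothesis of residual smallness, see Kearnes \cite{Ke}. Sections 3 and 4 confront the construction with a law. Two ingredients have precedents. Abelian subgroups of $G\times G$ also occur in the study of the congruence extension property \cite{BKP}. Refuting a law by letting each of its letters make one step along a path goes back to the classical proofs that free groups are residually finite; see also Ab\'ert \cite{A}. Here there is no set on which the letters act, and its role is taken by the familiar observation that a circuit of local gates transmits information at bounded speed.

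\bigskip
\begin{center}\sc Basic conventions\end{center}\medskip

The letter $\C$ denotes a semi-abelian category \cite{BB}. Kernels are called \emph{normal} subobjects (they are called proper in \cite{HL}). We write $\sigma_k$ for the canonical section of the $k$-th projection of a product, and $\gen{f,g}$ for the morphism on a sum with components $f$ and $g$.

A class $\K$ of objects of $\C$ is \emph{admissible} if it is closed under isomorphisms, subobjects and finite products. It has the \emph{amalgamation property} if for all monomorphisms $j_1\colon H\to G_1$ and $j_2\colon H\to G_2$ between objects of $\K$ there are $D\in\K$ and monomorphisms $g\colon G_1\to D$ and $h\colon G_2\to D$ with $gj_1=hj_2$. If this square can always be chosen to be a pullback, $\K$ has the \emph{strong} amalgamation property.

In a group, $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. A law $w=1$ is \emph{non-trivial} if $w\ne1$ in the free group.

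\section{Commutators with an abelian subobject}

Let $\iota\colon(X|Y)\to X+Y$ be the kernel of the canonical morphism $X+Y\to X\times Y$. The \emph{commutator} $[X,Y]$ of subobjects $x\colon X\to A$ and $y\colon Y\to A$ is the image of $\gen{x,y}\iota$. We use the following standard facts \cite{BB,HL,MM}.

\begin{enumerate}
\item[(C1)] One has $[X,Y]=0$ if and only if some morphism $X\times Y\to A$ restricts to $x$ and $y$. We then say that $X$ and $Y$ \emph{commute}. An object commuting with itself is \emph{abelian}, and is an internal abelian group.
\item[(C2)] The image of a morphism defined on a finite product is the join of the images of the factors.
\item[(C3)] The commutator $[X,A]$ is normal in $A$, and $X$ is normal in $A$ if and only if $[X,A]\le X$.
\end{enumerate}

Let $u\colon U\to G$ be a monomorphism with $U$ abelian. Throughout the paper we attach to it the object and monomorphisms
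\begin{equation}\label{Sab}
S=G\times G,\qquad a=(u,u)\colon U\to S,\qquad b=(u,0)\colon U\to S.
\end{equation}
The two copies $a(U)$ and $b(U)$ of $U$ are independent, and yet the second may lie in the normal closure of the first.

\begin{lemma}\label{link}
With this notation:
\begin{enumerate}
\item there is a monomorphism $e\colon U\times U\to S$ with $e\sigma_1=a$ and $e\sigma_2=b$;
\item if $U\le[U,G]$, then $b(U)\le[a(U),S]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Compose the automorphism $(x,y)\mapsto(x+y,x)$ of $U\times U$ with $u\times u$.

(2) The morphism $\gen{a,\sigma_1}\colon U+G\to G\times G$ has components $\gen{u,1_G}$ and $\gen{u,0}$. The second factors through $U\times G$, so it vanishes on $(U|G)$. Hence $[a(U),\sigma_1(G)]=\sigma_1([U,G])$. The left side is contained in $[a(U),S]$, and the right side contains $\sigma_1(U)=b(U)$.
\end{proof}

\noindent\textbf{Example:} In the category of groups, $[X,Y]$ is the usual commutator subgroup. Write $[g,G]$ for $[\gen g,G]$. A group $G$ is called \emph{residually central} if $g\notin[g,G]$ for all $g\neq1$. So a group which is not residually central has a non-trivial cyclic subgroup $U$ with $U\le[U,G]$. In a non-abelian simple group every cyclic subgroup satisfies this inclusion.

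\section{Chains of commuting subobjects}

We keep the notation \eqref{Sab}. Given monomorphisms $f_1,\dots,f_n\colon S\to D$, put
\[
S_i=f_i(S),\qquad K_i=S_1\vee\dots\vee S_i,\qquad U_i=f_ib(U),\qquad U_0=f_1a(U),
\]
and $K_i=0$ for $i\le0$.

\begin{defi}\label{chain}
These monomorphisms form a \emph{chain of length $n$} on $(G,U)$ if
\begin{enumerate}
\item[(i)] $f_ib=f_{i+1}a$ for $1\le i<n$;
\item[(ii)] $S_i$ commutes with $K_{i-2}$ for $1\le i\le n$;
\item[(iii)] for $1\le i\le n$ there is a monomorphism $K_{i-1}\times U\to D$ which restricts to the inclusion on $K_{i-1}$ and to $f_ib$ on $U$.
\end{enumerate}
\end{defi}

In a chain, $S_i$ contains both $U_{i-1}=f_ia(U)$ and $U_i$, and (iii) gives
\begin{equation}\label{new}
U_i\cap K_{i-1}=0.
\end{equation}
If $U\le[U,G]$, then Lemma \ref{link} gives
\begin{equation}\label{step}
U_i\le[U_{i-1},S_i].
\end{equation}

\begin{prop}\label{exist}
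Let $\K$ be an admissible class with the amalgamation property, and let $U$ be an abelian subobject of $G\in\K$. For every $n\ge1$, some object of $\K$ contains a chain of length $n$ on $(G,U)$.
\end{prop}

\begin{proof}
For $n=1$ take $D=S$ and $f_1=1_S$. Suppose that $f_1,\dots,f_n$ is a chain in $D\in\K$, and let $j\colon K_{n-1}\times U\to D$ be the monomorphism given by (iii) for $i=n$. The top and left arrows below are monomorphisms between objects of $\K$. Amalgamating them, we obtain a commutative square of monomorphisms with $D'\in\K$:
\[
\begin{array}{ccc}
K_{n-1}\times U\times U&\xrightarrow{\ j\times1\ }&D\times U\\[4pt]
{\scriptstyle 1\times e}\Big\downarrow&&\Big\downarrow{\scriptstyle g}\\[4pt]
K_{n-1}\times S&\xrightarrow{\quad h\quad}&D'.
\end{array}
\]
Regard $D$ as a subobject of $D'$ through $g\sigma_1$. Then $f_1,\dots,f_n$ is still a chain. Put $f_{n+1}=h\sigma_2$, and restrict the square to the three factors of its upper left corner.

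On $K_{n-1}$ we find that $h\sigma_1$ is the inclusion. So $h$ shows that $S_{n+1}$ commutes with $K_{n-1}$, which is (ii). On the first copy of $U$ we find $f_nb=f_{n+1}a$, which is (i). On the second copy we find $g\sigma_2=f_{n+1}b$. So the restriction of $g$ to $K_n\times U$ is the monomorphism required in (iii).
\end{proof}

Although a chain involves many copies of $S$, two diagonal copies suffice to carry $U_0$ along it. This yields a first application, which is not needed in the later sections.

\begin{theorem}\label{powers}
Suppose that $\C$ has the amalgamation property, and let $U$ be an abelian subobject of $G$ with $U\le[U,G]$. Then every finite power $U^n$ is a subobject of a quotient of the fixed object $U+S+S$.
\end{theorem}

\begin{proof}
Take a chain of length $n\ge2$ in an object $D$. For $\epsilon\in\{0,1\}$, let $P_\epsilon$ be the product of copies of $S$ indexed by those $i\in\{1,\dots,n\}$ with $i\equiv\epsilon\pmod 2$. There is a morphism $\varphi_\epsilon\colon P_\epsilon\to D$ with $\varphi_\epsilon\sigma_i=f_i$ for all such $i$. Indeed, once it is defined on the factors of index less than $i$, its image lies in $K_{i-2}$ by (C2), and (ii) extends it to the factor of index $i$.

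Let $\Delta\colon S\to P_\epsilon$ be the diagonal, put $d_\epsilon=\varphi_\epsilon\Delta$, and let
\[
E=U_0\vee d_0(S)\vee d_1(S).
\]
This is a quotient of $U+S+S$. We show by induction that $U_i\le E$. Suppose that $U_{i-1}\le E$, and let $\epsilon\equiv i$. The morphisms
\[
\gen{\sigma_ia,\Delta},\ \gen{\sigma_ia,\sigma_i}\colon U+S\to P_\epsilon
\]
agree on $(U|S)$: their $i$-th components are equal, and their other components, $\gen{0,1_S}$ and $0$, both vanish there. Composing with $\varphi_\epsilon$ gives
\[
\gen{f_ia,d_\epsilon}\iota=\gen{f_ia,f_i}\iota.
\]
The left side factors through $E$. The image of the right side is $[U_{i-1},S_i]$, which contains $U_i$ by \eqref{step}. So $U_i\le E$.

Finally, (iii) and (C2) show inductively that $U_1\vee\dots\vee U_n\cong U^n$.
\end{proof}

Call $G$ \emph{solvable} if iterating $X\mapsto[X,X]$ from $G$ reaches $0$, and \emph{nilpotent} if iterating $X\mapsto[X,G]$ does.

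\begin{cor}\label{locfin}
Let $G$ be a finite algebra in a locally finite semi-abelian variety with the amalgamation property. If a minimal non-zero normal subalgebra $N$ of $G$ contains a non-zero abelian subalgebra, then $[N,G]=0$. If $G$ is solvable, then it is nilpotent.
\end{cor}

\begin{proof}
Let $0\ne U\le N$ be abelian. By (C3), $[U,G]$ is normal and contained in $N$, so it is $0$ or $N$. In the second case Theorem \ref{powers} applies, which is impossible because $U+S+S$ is finite. So $[U,G]=0$. By (C3) again $U$ is normal, whence $U=N$.

If $G$ is solvable, the last non-zero term of the derived series of any such $N$ is abelian, so $[N,G]=0$. The second assertion follows by induction on the order, applied to $G/N$.
\end{proof}

\noindent\textbf{Example:} Theorem \ref{powers} fails for non-abelian $U$. The variety of Boolean rings, not necessarily unital, is locally finite and has the amalgamation property, while $U=G=\mathbb F_2$ satisfies $U=[U,G]$.

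\section{Amalgamation in varieties of groups}

We first show that a law limits the distance over which conjugation can travel.

\begin{lemma}\label{law}
For every non-trivial group law there is an integer $m\ge2$ with the following property. Let $D$ be a group satisfying the law, and let $S_1,\dots,S_m$ be subgroups such that $[S_i,S_j]=1$ whenever $|i-j|\ge2$. Then
\[
k^{s_1s_2\cdots s_m}\in\gen{S_1,\dots,S_{m-1}}\qquad\text{for all }k\in S_1\text{ and }s_i\in S_i.
\]
\end{lemma}

\begin{proof}
Write the law as a non-empty reduced word. Replace each variable by a product of two new variables, using different pairs for different variables. We obtain a consequence
\begin{equation}\label{word}
x_{l_1}^{e_1}x_{l_2}^{e_2}\cdots x_{l_m}^{e_m}=1,\qquad e_j=\pm1,\quad l_j\ne l_{j+1},\quad m\ge2.
\end{equation}
This defines $m$.

Given $s_1,\dots,s_m$, assign to the variable $x_l$ the value
\[
\prod_{i\,:\,l_i=l}s_i^{e_i}.
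\]
No two indices in this product are adjacent, so its factors commute. The $j$-th letter of \eqref{word} therefore takes the value
\[
z_j=\prod_{i\,:\,l_i=l_j}s_i^{e_ie_j}=R_j\,s_j\,L_j,
\]
with $R_j\in\gen{S_i: i\ge j+2}$ and $L_j\in\gen{S_i: i\le j-2}$. We claim that
\[
z_1\cdots z_j=(R_1\cdots R_j)(s_1\cdots s_j)(L_1\cdots L_j).
\]
This holds for $j=1$. It passes from $j$ to $j+1$ because $R_{j+1}$ commutes with $s_1,\dots,s_j$ and $L_1,\dots,L_j$, while $s_{j+1}$ commutes with $L_1,\dots,L_j$.

For $j=m$ the left side is $1$. Hence $s_1\cdots s_m=R^{-1}L^{-1}$ with $R\in\gen{S_i: i\ge3}$ and $L\in\gen{S_i: i\le m-2}$. Since $k$ commutes with $R$, we get $k^{s_1\cdots s_m}=LkL^{-1}$, which lies in $\gen{S_1,\dots,S_{m-1}}$.
\end{proof}

\begin{theorem}\label{rescentral}
Let $\K$ be an admissible class of groups with the amalgamation property. If some non-trivial law holds throughout $\K$, then every group in $\K$ is residually central.
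\end{theorem}

\begin{proof}
Otherwise some $G\in\K$ has a cyclic subgroup $U\ne1$ with $U\le[U,G]$. Let $m$ be given by Lemma \ref{law}. By Proposition \ref{exist} there is a chain of length $m$ on $(G,U)$ in a group $D\in\K$. Put
\[
N_i=\gen{\,k^{s_1\cdots s_i}: k\in U_0,\ s_1\in S_1,\dots,s_i\in S_i\,},\qquad N_0=U_0.
\]
Then $N_i$ contains every conjugate of $N_{i-1}$ by an element of $S_i$. So if $U_{i-1}\le N_{i-1}$, then $[U_{i-1},S_i]\le N_i$, and $U_i\le N_i$ by \eqref{step}. By induction, $U_m\le N_m$.

On the other hand $U_0\le S_1$, and condition (ii) allows us to apply Lemma \ref{law}. It gives $N_m\le K_{m-1}$. By \eqref{new} we obtain $U_m=1$, contradicting $U_m\cong U$.
\end{proof}

Closure under quotients enters only in the next lemma.

\begin{lemma}\label{seed}
A non-abelian variety $\V$ of groups with the amalgamation property contains a group which is not residually central.
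\end{lemma}

\begin{proof}
Choose $G=\gen{x,y}$ in $\V$ with $c=[x,y]\ne1$. Factor out a normal subgroup which is maximal among those not containing $c$. We may thus assume that every non-trivial normal subgroup of $G$ contains $c$. If $c$ is not central, then $[c,G]$ is such a subgroup, and we are done.

Suppose that $c$ is central. Every non-trivial subgroup of $\gen c$ is then normal and contains $c$, so $c$ has prime order $p$. As $[x^p,y]=c^p=1$, the element $x^p$ is central. Let $\gen t$ be a cyclic group of the same order as $\gen x$, and put
\[
E=(G\times\gen t)/\gen{(x^p,t^{-p})}\in\V.
\]
The group $G$ embeds in $E$, because $t^{pk}=1$ implies $x^{pk}=1$. The element $z=xt^{-1}$ of $E$ satisfies $z^p=1$ and $[z,y]=c$. In particular $z$ is not central, whereas $c$ is. So $H=\gen{z,c}$ is elementary abelian of order $p^2$, and has an automorphism exchanging $z$ and $c$.

Amalgamate the inclusion $H\to E$ with its composite with this automorphism. We get $D\in\V$ and embeddings $g,h\colon E\to D$ with $g(z)=h(c)$ and $g(c)=h(z)$. Call these two elements $v$ and $w$ respectively. Then
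\[
w=[v,g(y)]\qquad\text{and}\qquad v=[w,h(y)].
\]
So the normal subgroup $[v,D]$ contains $w$, and hence contains $v\ne1$.
\end{proof}

\begin{theorem}\label{main}
For a variety $\V$ of groups the following are equivalent:
\begin{enumerate}
\item $\V$ has the amalgamation property;
\item $\V$ has the strong amalgamation property;
\item every isomorphism between two subgroups of a group $G\in\V$ extends to an automorphism of some group in $\V$ containing $G$;
\item $\V$ consists of abelian groups, or is the variety of all groups.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (4). If $\V$ is non-abelian, Lemma \ref{seed} and Theorem \ref{rescentral} show that it satisfies no non-trivial law. So it contains all groups.

The remaining implications are classical. For (4) $\Rightarrow$ (2), use pushouts of $\mathbb Z/n$-modules, $n\ge0$, or free products with amalgamation \cite{S}. The implication (2) $\Rightarrow$ (1) is trivial.

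(4) $\Rightarrow$ (3). For all groups this is the theorem of Higman, Neumann and Neumann \cite{HNN}. If $\V$ is abelian and $\theta\colon H\to H'$ is the given isomorphism, divide $G\otimes\mathbb Z[t,t^{-1}]$ by the submodule generated by the elements $th-\theta(h)$, $h\in H$. A non-zero element of this submodule has non-zero terms in at least two degrees. So $G$ embeds in the quotient, where multiplication by $t$ extends $\theta$.

(3) $\Rightarrow$ (1). Given monomorphisms $j_i\colon H\to G_i$, extend the isomorphism $(j_1(h),1)\mapsto(1,j_2(h))$ to an automorphism $\theta$ of a group in $\V$ containing $G_1\times G_2$. Then $\theta\sigma_1j_1=\sigma_2j_2$.
\end{proof}

\begin{cor}
The first-order theory of a variety of groups has a model completion if and only if the variety is abelian.
\end{cor}

\begin{proof}
We use three facts from Eklof and Sabbagh \cite{ES}. The models of a universal theory with a model completion have the amalgamation property. The theory of groups has no model completion. The theory of modules over a coherent ring, such as $\mathbb Z/n$ for $n\ge0$, has one. Now apply Theorem \ref{main}.
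\end{proof}

\begin{rem}
In Lemma \ref{seed} and Proposition \ref{exist}, each amalgamating group may be replaced by the subgroup generated by the two images. The proof of (1) $\Rightarrow$ (4) then involves only finitely generated groups. So in every non-abelian variety other than that of all groups, amalgamation already fails for some finitely generated $H$, $G_1$ and $G_2$.
\end{rem}

\noindent\textbf{Example:} In Theorem \ref{rescentral}, ``residually central'' cannot be replaced by ``abelian''. The groups of exponent dividing $4$ in which all involutions are central form a quasivariety containing the quaternion group, and this class has the amalgamation property; see \cite{CSW}.

\section{Amalgamation in varieties of Lie algebras}

Let $\mathbb K$ be any field. To avoid confusion with commutators of subobjects, we write the Lie product as juxtaposition, with $xyz=(xy)z$. For subspaces $X$ and $Y$, we write $XY$ for the span of the products $xy$. A sequence $T_0,\dots,T_n$ of subalgebras of a Lie algebra is a \emph{path} if $T_iT_j=0$ whenever $|i-j|\ge2$. For a path, let $M_r$ be the subalgebra generated by $T_0,\dots,T_r$, with $M_{-1}=0$. Thus $M_rT_i=0$ for $i\ge r+2$.

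\begin{lemma}\label{lielaw}
Let $D$ satisfy an identity $f=0$, where $f$ is a non-zero element of degree $m$ of a free Lie algebra, not necessarily homogeneous. Let $T_0,\dots,T_{m+1}$ be a path in $D$.
\begin{enumerate}
\item One has $t_0t_1\cdots t_{m+1}=0$ for all $t_i\in T_i$.
\item Let $W_j\subseteq T_j$, $0\le j\le m+1$, be subspaces such that, for $j\ge1$, $W_j$ lies in the subalgebra generated by $W_{j-1}T_j$. Then $W_{m+1}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The free Lie algebra embeds in the free associative algebra. So the image $F$ of $f$ there has degree $m$, and contains some monomial $X_{l_1}\cdots X_{l_m}$ with coefficient $\lambda\ne0$. Put
\[
x_l=\sum_{1\le i\le m,\ l_i=l}t_i,
\]
and let $X_l$ act on the right of $D$ as multiplication by $x_l$. Then $F$ acts as multiplication by $f(x_1,x_2,\dots)=0$.

We claim that for $0\le r\le m$ and all $k_1,\dots,k_r$,
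\[
t_0x_{k_1}\cdots x_{k_r}\equiv
\begin{cases}
t_0t_1\cdots t_r&\text{if }(k_1,\dots,k_r)=(l_1,\dots,l_r),\\
0&\text{otherwise}
\end{cases}
\pmod{M_{r-1}}.
\]
This is clear for $r=0$. Assume it for $r-1$, so that $q=t_0x_{k_1}\cdots x_{k_{r-1}}$ lies in $M_{r-1}$. Then $qt_i=0$ for $i>r$, and $qt_i\in M_{r-1}$ for $i<r$. The remaining term $qt_r$ occurs in $qx_{k_r}$ exactly when $k_r=l_r$, and it depends only on $q$ modulo $M_{r-2}$. This proves the claim.

Applying $F$ to $t_0$ now gives $\lambda\,t_0t_1\cdots t_m\in M_{m-1}$. Multiply by $t_{m+1}$.

(2) We show by induction on $j$ that $W_j$ is killed by all maps
\[
\delta\colon M_j\to D,\qquad q\mapsto qt_{j+1}\cdots t_{m+1}\qquad(t_i\in T_i).
\]
For $j=m+1$ this map is the inclusion, and we obtain the assertion. The case $j=0$ is (1).

The kernel of $\delta$ is a subalgebra. This is trivial for $j=m+1$. For $j\le m$, the elements $t_{j+2},\dots,t_{m+1}$ annihilate $M_j$, so the Jacobi identity gives $\delta(qq')=\delta(q)q'+q\,\delta(q')$. By the induction hypothesis the kernel contains $W_{j-1}T_j$. Hence it contains $W_j$.
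\end{proof}

The ideal generated by a subspace involves repeated multiplications, whereas Lemma \ref{lielaw} allows only one at each step. Perfect subalgebras remove this difficulty.

\begin{lemma}\label{perfect}
If $W$ is a subalgebra of a Lie algebra $T$ and $WW=W$, then the subalgebra $Z$ generated by $WT$ is an ideal of $T$ containing $W$.
\end{lemma}

\begin{proof}
Clearly $W=WW\subseteq Z$. For $w,w'\in W$ and $t,t'\in T$,
\[
(ww')tt'=(wtt')w'+(wt)(w't')+(wt')(w't)+w(w'tt')\in Z.
\]
So $(WT)T\subseteq Z$. Since multiplications are derivations, $ZT\subseteq Z$.
\end{proof}

\begin{theorem}\label{lie}
A variety of Lie algebras over $\mathbb K$ has the amalgamation property if and only if it consists of abelian algebras or is the variety of all Lie algebras.
\end{theorem}

\begin{proof}
Vector spaces can be amalgamated. So can Lie algebras over a field, since the factors embed in their free product with amalgamation \cite{BK}. Conversely, suppose that $\V$ is non-abelian, has the amalgamation property and satisfies a non-zero identity of degree $m$. As in Lemma \ref{seed}, there is $L\in\V$ with an element $c=xy\ne0$ lying in every non-zero ideal. The ideal $I$ generated by $c$ is minimal, so the ideal $II$ is $0$ or $I$.

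\emph{Suppose that $II=0$.} There are $z,s\in L$ such that $zs$ is non-zero and commutes with $z$. Indeed, take $(z,s)=(x,y)$ if $c$ is central; otherwise take $z=c$ and any $s$ with $cs\ne0$. In $L\times L$, the elements $(z,z)$ and $(zs,0)=(z,z)(s,0)$ form a basis of an abelian subalgebra. Amalgamate two copies of $L\times L$ over this subalgebra, exchanging the two basis elements. We obtain $G\in\V$ and independent commuting elements $v,w\in G$ with $w\in vG$ and $v\in wG$. Their span $U$ is an abelian subalgebra with $U\subseteq UG$.

By Proposition \ref{exist}, some algebra in $\V$ contains a chain of length $m+2$ on $(G,U)$. In $S$ we have $b(U)\subseteq a(U)(G\times0)$, so $U_i\subseteq U_{i-1}S_i$. Lemma \ref{lielaw}(2), with $T_j=S_{j+1}$ and $W_j=U_{j+1}$, gives $U_{m+2}=0$, a contradiction.

\emph{Suppose that $II=I$.} Take $G=L$ and $U=\mathbb Kc$. The element $c$ is not central, since otherwise $I=\mathbb Kc$ would be abelian. So $cG$ generates the ideal $I$. It follows that the ideal of $S$ generated by $a(U)$, which contains $cG\times cG$, contains $I\times I$.

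Take a chain of length $2m+5$ on $(G,U)$ in an algebra of $\V$, and put $P_i=f_i(I\times I)$. Then $P_iP_i=P_i$ and $U_i\subseteq P_i$, and $P_i$ lies in the ideal of $S_i$ generated by $U_{i-1}$. For $0\le j\le m+1$ set
\[
T_j=S_{2j+1}\vee S_{2j+2}\vee S_{2j+3},\qquad W_j=P_{2j+3}.
\]
By condition (ii), the $T_j$ form a path. For $j\ge1$, the ideal of $T_j$ generated by $W_{j-1}=P_{2j+1}$ contains successively $U_{2j+1}$, $P_{2j+2}$, $U_{2j+2}$ and $P_{2j+3}=W_j$. By Lemma \ref{perfect}, $W_j$ therefore lies in the subalgebra generated by $W_{j-1}T_j$. Lemma \ref{lielaw}(2) gives $W_{m+1}=0$, contradicting $W_{m+1}\cong I\times I$.
\end{proof}

\end{document}
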